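\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{times}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{A mass gap for the massive Sine-Gordon and Schwinger models\\ at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the massive Sine-Gordon model with vacuum angle $\theta$ for $4\pi\le\beta^2<6\pi$. The case $\beta^2=4\pi$ is the massive Schwinger model. For every coupling and every $\theta\notin\pi\Z$ we prove exponential decay of correlations, uniformly in the lattice spacing and the volume. The continuum theory therefore has a mass gap and no critical point away from the symmetric angles, in agreement with Coleman's picture. The proof combines a monotone stochastic control representation, the height gap of the free field, and a sharp threshold argument which survives the continuum limit.
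\end{abstract}

\section{Introduction}

The subject of this article is the measure on $\mathscr{S}'(\R^2)$ formally given by
\begin{equation}\label{eq:formal}
\dd\nu_\theta=\frac1Z\exp\Big(\lambda\int_{\R^2}\llbracket\cos(\beta\varphi+\theta)\rrbracket\,\dd x\Big)\dd\mu ,
\end{equation}
where $\mu$ is the Gaussian free field with covariance $(m^2-\Delta)^{-1}$ and the brackets denote Wick ordering. For $\beta^2=4\pi$ this is the bosonised form of quantum electrodynamics in two dimensions, the massive Schwinger model \cite{CJS,Col}. The mass $m$ is proportional to the charge, $\lambda$ to the fermion mass, and $\varphi+\theta/\beta$ to the electric field. Other values of $\beta$ correspond to an additional Thirring interaction.

In Coleman's picture \cite{Col}, the only phase transition of the Schwinger model with $\lambda>0$ lies on the line $\theta=\pi$, where heavy fermions break charge conjugation. Numerically the broken phase ends at an Ising critical point \cite{BSBH}. Everywhere else the theory should have a mass gap. Changing the sign of $\lambda$ shifts $\theta$ by $\pi$, so a statement about all real $\lambda$ has to exclude $\theta\in\pi\Z$.

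The measure \eqref{eq:formal} was studied at weak coupling by Fr\"ohlich and Seiler \cite{FS}. Barashkov \cite{Bar} treated $\beta^2<4\pi$, $\theta=0$ by stochastic control. He coupled the field to the free field with a bounded drift for every $\lambda$, and obtained the Osterwalder--Schrader axioms and exponential decay for small $|\lambda|$. Gubinelli and Meyer \cite{GM} extended the small coupling theory to $\beta^2<6\pi$. In that range Bauerschmidt and Bodineau \cite{BB} controlled the renormalised potential, following \cite{BK}, and Bauerschmidt and Hofstetter \cite{BH} constructed a coupling on the torus. The ultraviolet problem in finite volume beyond $6\pi$ is the subject of \cite{Mey,BRV,Radu}. Mass gaps without a small parameter have been obtained for models with $m=0$, for instance at the free fermion point \cite{BW} and for the convex sinh-Gordon interaction \cite{ABBD}.

We are not aware of a result in the literature which gives a gap for \eqref{eq:formal} at intermediate coupling and $\theta\notin\pi\Z$. The potential is not convex, the charge expansion has complex weights, and the Lee--Yang and GHS theorems do not apply. We replace these tools by a planar argument.

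\subsection{Results}

Let $\T=\eps\Z^2/N\Z^2$, with $\eps$ a negative power of $2$ and $N\in\mathbb N$, and write $\int f=\eps^2\sum_{x\in\T}f(x)$. The regularised measure is
\[
\nu_\theta^{\eps,N}(\dd\varphi)\propto\exp\Big(-\tfrac12\langle\varphi,(m^2-\Delta)\varphi\rangle+\lambda\eps^{-\beta^2/4\pi}\int\cos(\beta\varphi+\theta)\Big)\dd\varphi .
\]
Throughout, $m>0$ and $\lambda\in\R$ are arbitrary. For a set $U$ let $n(U)$ be the number of unit squares needed to cover it.

\begin{theorem}\label{thm:main}
Let $4\pi\le\beta^2<6\pi$ and $\theta\notin\pi\Z$. There are $C,c,\eps_0,N_0>0$ such that for all $\eps\le\eps_0$, $N\ge N_0$ and all bounded functions $F$ of $\varphi|_U$ and $G$ of $\varphi|_V$,
\begin{equation}\label{eq:main}
|\Cov_{\nu_\theta^{\eps,N}}(F,G)|\le C\,n(U)\,\|F\|_\infty\|G\|_\infty\,e^{-c\operatorname{dist}(U,V)} .
\end{equation}
The constants are uniform for $\theta$ in compact subsets of $\R\setminus\pi\Z$.
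\end{theorem}

\begin{theorem}\label{thm:gap}
Under the same assumptions the measures $\nu_\theta^{\eps,N}$ are tight on $\mathscr S'(\R^2)$. Every limit point as $\eps\to0$, $N\to\infty$ is translation invariant, is reflection positive and has Gaussian tails. Its Osterwalder--Schrader Hamiltonian has a unique vacuum and spectrum contained in $\{0\}\cup[c,\infty)$.
\end{theorem}

We do not address uniqueness or rotation invariance of the limit point, and we make no claim for $\theta\in\pi\Z$ or $\beta^2<4\pi$.

Let us outline the proof. For $h\in\R^\T$ let
\[
\mu_h(\dd\phi)\propto\exp\Big(-\tfrac12\langle\phi,(m^2-\Delta)\phi\rangle+\langle h,\phi\rangle+\lambda\eps^{-\beta^2/4\pi}\int\cos\beta\phi\Big)\dd\phi,\qquad h_*=\pi m^2/\beta .
\]
By symmetry we may assume $\theta\in(0,\pi)$. Then $\phi=\varphi+\theta/\beta$ has law $\mu_h$ with the constant field $h=m^2\theta/\beta\in(0,h_*)$. The first step is a coupling in the spirit of \cite{Bar,BH}, with the additional feature that it is strictly monotone in $h$. Here $B(x,r)$ is the box of radius $r$ around $x$.

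\begin{theorem}\label{thm:coupling}
Let $\beta^2<6\pi$. There are a free field $W$ and fields $\phi^h\sim\mu_h$, $h\in\R^\T$, on one probability space, and constants $C,c_0,C_1>0$ independent of $\eps,N$, such that:
\begin{enumerate}
\item[(i)] $\|\phi^h-W-(m^2-\Delta)^{-1}h\|_{C^{1/2}}\le C$;
\item[(ii)] if $h'\ge h+\delta$ with a constant $\delta\ge0$, then $\phi^{h'}\ge\phi^h+c_0\delta$;
\item[(iii)] if $h'\ge h+C_1R\,\one_{B(x,r+2)}$ with $R\ge0$, then $\phi^{h'}\ge\phi^h+R\,\one_{B(x,r)}$.
\end{enumerate}
\end{theorem}

Next we compare two independent copies through $X=(\phi^1-\phi^2)/\sqrt2$. We extend $X$ to the edges by Brownian bridges and write $\{X>a\}$ for the set of edges on which it stays above $a$. The two copies can be exchanged on any cluster of $\{X>0\}$. If the second copy has the larger external field, this makes long clusters unlikely. Write $A(x,r,R)=B(x,R)\setminus B(x,r)$.

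\begin{theorem}\label{thm:defect}
Let $\beta^2<6\pi$. There is $r_0$ with the following property. Let $r\ge r_0$, $N\ge10r$, and let $h,h'\in[-2h_*,2h_*]$ be constants with $h'-h\ge r^{-1/80}$. If $J$ is a set of points at mutual distances at least $7r$, then under $\mu_h\otimes\mu_{h'}$
\[
\PP\big(\{X>0\}\text{ crosses }A(x,r,2r)\text{ for all }x\in J\big)\le e^{-\sqrt r\,|J|}.
\]
\end{theorem}

Theorem \ref{thm:main} needs such a bound for $h=h'$. We prove it even when the fields favour $X>0$. For $s\in[0,h_*/2]$ put $\PP_s=\mu_{h_*-s}\otimes\mu_s$.

\begin{theorem}\label{thm:perc}
Let $4\pi\le\beta^2<6\pi$ and $s>0$. There are $C,c>0$ such that for $\eps$ small, $N$ large and all $R\le N/4$,
\[
\PP_s\big(\{X>0\}\text{ crosses }A(0,1,R)\big)\le Ce^{-cR}.
\]
\end{theorem}

The reason is the following. Under $\PP_0$ the law of $X$ is invariant under $X\mapsto b-X$, where
\[
b=\sqrt2\,\pi/\beta .
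\]
The free field has the height gap $2\gamma=\sqrt{\pi/2}$ of Schramm and Sheffield \cite{SS}, and in the continuum a path above $0$ cannot cross a path below $2\gamma$. The inequality $b\le2\gamma$ is exactly $\beta^2\ge4\pi$. In this range $\{X>0\}$ is thus at most critical under $\PP_0$, and a sharp threshold makes it subcritical for $s>0$. Influence inequalities applied to the lattice variables lose a factor which diverges as $\eps\to0$. We count pivotal \emph{boxes} instead and make them effective by Theorem \ref{thm:coupling}(iii).

Several ingredients are borrowed. The control representation comes from \cite{BG,Bar,BH}, in the form of stochastic localisation \cite{Eld,BBD}. Cluster swapping is due to Sheffield \cite{She}, after van den Berg \cite{vdB}; see \cite{EHL} for a recent use. Planar non-coexistence was used to prove uniqueness for lattice models in \cite{Hag,She}. The bias of cluster signs by their mass appears in \cite{CJN}, and sprinkled decoupling for the free field in \cite{PR}. Our threshold argument descends from Kesten's \cite{Kes}, and the local surgery is in the spirit of \cite{DGRS}.

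\medskip\noindent\textbf{Structure of the article.} Section \ref{sec:prelim} collects notation and known results. Theorems \ref{thm:coupling} and \ref{thm:defect} are proved in Sections \ref{sec:coupling} and \ref{sec:defect}. Section \ref{sec:height} derives crossing estimates from the height gap, and Section \ref{sec:sharp} contains the sharp threshold. Theorems \ref{thm:perc}, \ref{thm:main} and \ref{thm:gap} are proved in Section \ref{sec:final}. Two technical estimates are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Distances are taken in the sup norm, and we ignore the rounding of boxes to the lattice. Constants $C,c>0$ may depend on $\beta,m,\lambda$ and on a positive lower bound for $s$, but never on $\eps,N$. A statement holds \emph{for fine cutoffs} if it holds for $\eps$ small and $N$ large, depending on the quantities fixed before.

\subsection{The renormalised potential}

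For $t\ge0$ put $M=(m^2+t)^{1/2}$ and $G_t=(M^2-\Delta)^{-1}$. Let $\mu_{t,y}$ be the measure $\mu_y$ with $m$ replaced by $M$, and let $a_t(y)\in\R^\T$ be its mean. These measures are ferromagnetic. They satisfy the FKG inequality, also after conditioning on some of the coordinates, and the Jacobian of $a_t$ has nonnegative entries. Write
\[
e_t(y)=a_t(y)-G_ty=-G_t\nabla V_t(G_ty),\qquad V_t(u)=-\log\E\exp\Big(\lambda\eps^{-\beta^2/4\pi}\int\cos\beta(u+\zeta)\Big),
\]
where $\zeta$ is centred Gaussian with covariance $G_t$.

\begin{lemma}\label{lem:uv}
Let $\beta^2<6\pi$. There are $t_1,C$ such that, with $\kappa_t=CM^{-2+\beta^2/4\pi}$, for $t\ge t_1$ and all $y,g$,
\[
\|e_t(y)\|_\infty\le\kappa_t,\qquad\|e_t(y+G_t^{-1}g)-e_t(y)\|_\infty\le\kappa_t\|g\|_\infty .
\]
\end{lemma}

For a proof see Appendix \ref{app:uv}.

\subsection{Metric graphs and percolation}

To a function $X$ on $\T$ we associate its linear interpolation plus an independent standard Brownian bridge of length $1$ on each edge. When functions are compared we use the same bridges. Given the vertex values, the edge $uv$ belongs to $\{X>0\}$ with probability $1-\exp(-2X_u^+X_v^+)$, independently of the other edges. A dual edge is \emph{dual-open} if the edge it crosses is not in $\{X>0\}$. Dual paths and circuits consist of dual-open edges unless we say otherwise.

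For $X=W$ this is the free field on the metric graph. The mass is represented by an edge of conductance $\eps^2m^2$ from each vertex to a boundary vertex. We use the following results.

\begin{enumerate}
\item[(F1)] \emph{Isomorphism} (\cite{Lup}, \cite[Section 2]{ALS}). Consider the free field on a finite metric graph with boundary values $u\ge0$. Half its square is the occupation field of a loop soup of intensity $1/2$ together with an independent Poisson process of boundary excursions. The excursions from $x$ to $y$ have intensity $\frac12u(x)u(y)$ times the excursion measure. The sign clusters are the clusters of these paths. Those containing an excursion are positive, and the others have independent symmetric signs. In particular, the absolute value increases stochastically with the domain and with $u$.

\item[(F2)] \emph{Height gap} (\cite[Sections 4 and 5.2]{ALS}). Let $\Psi$ be the massless metric graph free field in a square $\Omega$, with boundary values $\pm\gamma=\pm\sqrt{\pi/8}$ on complementary arcs $\partial_\pm$. Let $\mathbb A_+$ be the set joined to $\partial_+$ in $\{\Psi>-\gamma\}$, and $\mathbb A_-$ the set joined to $\partial_-$ in $\{\Psi<\gamma\}$. As $\eps\to0$ the field and the sets $\mathbb A_\pm\cup\partial\Omega$ converge jointly in law, the sets in the Hausdorff metric. The level line of the limiting field is an SLE$_4$ and divides $\Omega$ into two Jordan domains $\Omega_\pm$. The limit of $\mathbb A_\pm\cup\partial\Omega$ is contained in $\overline{\Omega}_\pm\cup\partial\Omega$.

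\item[(F3)] \emph{RSW} (\cite[Theorem 1]{KT}). For each aspect ratio there is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. For any positively associated bond percolation on $\Z^2$ which is invariant under the lattice symmetries, $\PP(\text{long crossing})\ge\psi(\PP(\text{short crossing}))$ for all rectangles of that shape. We apply this to the periodic lift of the dual configuration.

\item[(F4)] \emph{Gaussian H\"older inequality} (\cite[Theorem 1]{CDP}). If the covariance of a Gaussian vector $(Y_1,\dots,Y_k)$ is at most $p$ times its block diagonal part, then $\E\prod f_i(Y_i)\le\prod\|f_i(Y_i)\|_p$ for $f_i\ge0$.
\end{enumerate}

The hypothesis of (F4) holds with a fixed $p$ for the restrictions of $W$ to boxes at mutual distances at least $4$. Indeed, for cutoff functions $\chi_i$ with disjoint supports we have $\sum\|\chi_iv\|_{H^1}^2\le p\|v\|^2_{H^1}$, and the hypothesis is the dual inequality. We also use the Cameron--Martin bound
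\begin{equation}\label{eq:CM}
\PP(W+f\in E)\le e^{\langle f,G_0^{-1}f\rangle/2}\,\PP(W\in E)^{1/2}.
\end{equation}

\subsection{Cluster swapping}

Let $(\phi^1,\phi^2)\sim\mu_h\otimes\mu_{h'}$ with constants $h\le h'$. The \emph{clusters} of $X$ are the connected components of $\{X>0\}\cup\{X<0\}$, isolated vertices included.

\begin{lemma}\label{lem:swap}
Given the unordered pairs $\{\phi^1_x,\phi^2_x\}$ and the clusters, the signs of $X$ on the clusters are independent. For a cluster $K$,
\[
\PP(K\text{ positive})\big/\PP(K\text{ negative})=\exp\Big(-\sqrt2\,(h'-h)\int_K|X|\Big).
\]
\end{lemma}

\begin{proof}
The cosine and mass terms depend only on the unordered pairs. Given these, the signs of $X$ form an Ising model with couplings $|X_u||X_v|$ and fields $-\eps^2(h'-h)|X_u|/\sqrt2$. The edges of $\{X>0\}\cup\{X<0\}$ are its Edwards--Sokal bonds.
\end{proof}

\section{Proof of Theorem \ref{thm:coupling}}\label{sec:coupling}

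Let $\xi$ be a standard Brownian motion in $L^2(\T)$. For fixed cutoffs $a_t$ is Lipschitz, so we can solve
\[
\dd y_t=a_t(y_t)\,\dd t+\dd\xi_t,\qquad y_0=h .
\]
The solution has the law of $h+t\phi+\xi_t$ with $\phi\sim\mu_h$ independent of $\xi$. Indeed, the conditional law of $\phi$ given the latter process up to time $t$ is $\mu_{t,y_t}$, so this process solves the same equation, driven by its innovation. Hence $\phi^h=\lim_{t\to\infty}G_ty_t$ exists and has law $\mu_h$. Since $\partial_tG_t=-G_t^2$,
\begin{equation}\label{eq:control}
\phi^h=G_0h+\int_0^\infty G_te_t(y_t)\,\dd t+W,\qquad W=\int_0^\infty G_t\,\dd\xi_t ,
\end{equation}
and $W$ has covariance $\int_0^\infty G_t^2\,\dd t=G_0$. The process $e_t(y_t)$ is the optimal control for this decomposition of the free field. Fix $t_0\ge t_1$ with $\int_{t_0}^\infty\kappa_tM^{-2}\,\dd t\le1/2$.

\medskip\noindent\textbf{Proof of (i).} For $t\le t_0$ the representation above gives
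\[
a_t(y)=\E[a_{t_0}(y_{t_0})\mid y_t=y],\qquad \E[y_{t_0}\mid y_t=y]=y+(t_0-t)a_t(y).
\]
Therefore $e_t(y)=(1+(t_0-t)G_t)\,\E[e_{t_0}(y_{t_0})\mid y_t=y]$, which is bounded by $(1+t_0/m^2)\kappa_{t_0}$. Moreover $\|G_te\|_{C^{1/2}}\le CM^{-3/2}\|e\|_\infty$, and $M^{-3/2}\kappa_t$ is integrable in $t$ because $\beta^2<6\pi$. Now (i) follows from \eqref{eq:control}.

\medskip\noindent\textbf{Proof of (ii) and (iii).} Let $h'\ge h$ and let $y',y$ be the corresponding solutions. Their difference solves a linear equation whose matrix has nonnegative entries. So $y'_t-y_t\ge h'-h$ for all $t$, and $\phi^{h'}\ge\phi^h$.

Suppose in addition that $h'-h\ge G_{t_0}^{-1}g$ for some $g\ge0$. For $t\ge t_0$ put
\[
k_t=\|g\|_\infty\int_{t_0}^t\frac{\kappa_u}{m^2+u}\,\dd u\le\tfrac12\|g\|_\infty,\qquad \tilde y_t=y_t+G_t^{-1}(g-k_t).
\]
By Lemma \ref{lem:uv},
\[
\partial_t(\tilde y_t-y_t)=g-k_t-\kappa_t\|g\|_\infty\le a_t(\tilde y_t)-a_t(y_t).
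\]
Thus $\tilde y$ is a subsolution and $\tilde y_{t_0}\le y'_{t_0}$. The same positivity gives $\tilde y_t\le y_t'$ for $t\ge t_0$. Applying $G_t$ and letting $t\to\infty$, we obtain
\[
\phi^{h'}\ge\phi^h+\big(g-\tfrac12\|g\|_\infty\big)^+ .
\]
For (ii) take $g=\delta/(m^2+t_0)$. For (iii) take $g=2R\chi$, where $0\le\chi\le1$ equals $1$ on $B(x,r)$, vanishes outside $B(x,r+1)$ and has bounded second derivatives. \qed

\medskip
For two independent copies with constant fields in $[-2h_*,2h_*]$, part (i) gives
\begin{equation}\label{eq:XWI}
X=W+I,\qquad\|I\|_{C^{1/2}}\le C_0 ,
\end{equation}
with a free field $W$ and a deterministic constant $C_0$. The function $I$ is not independent of $W$.

\section{Decoupling}\label{sec:defect}

\subsection{Proof of Theorem \ref{thm:defect}}

To use Lemma \ref{lem:swap} we must know that long clusters carry mass. This is the content of the following Gaussian estimate, proved in Appendix \ref{app:mass}.

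\begin{lemma}\label{lem:mass}
There is $r_1$ such that for $N\ge10r_1$, small $\eta>0$ and each $z$ there is an event $\mathcal B_z$ with the following properties. It depends only on $W$ and the bridges in $O_z=B(z,r_1+2)$, and $\PP(\mathcal B_z)\le\eta$. Outside $\mathcal B_z$, for every $I$ with $\|I\|_{C^{1/2}}\le C_0$, every path of $\{W+I>\eta\}$ crossing $A(z,1,r_1)$ lies in a cluster $K$ of $\{W+I>0\}$ with
\[
\int_{K\cap O_z}(W+I)\ge\eta^{10}.
\]
\end{lemma}

Put $\delta=r^{-1/80}$ and $\eta=c_0\delta/(2\sqrt2)$, and replace $h$ by $h+\delta/2$. By Theorem \ref{thm:coupling}(ii) it is enough to bound the probability that $\{X>\eta\}$ crosses all the annuli, assuming now $h'-h\ge\delta/2$. Let $U=\bigcup_{x\in J}B(x,3r)$ and $M_K=\int_{K\cap U}|X|$. Call a cluster \emph{heavy} if $M_K\ge r^{3/4}$.

\medskip\noindent\textbf{Step 1.} Follow a crossing of $A(x,r,2r)$. Let $z_1$ be an integer point nearest to its start, and $z_{i+1}$ an integer point nearest to its last exit from $B(z_i,2r_1+10)$. This produces $n=\lfloor cr\rfloor$ points. The boxes $O_{z_i}$ lie in $B(x,3r)$ and are at mutual distances at least $4$, and the path crosses each $A(z_i,1,r_1)$. There are at most $Cr^2C^n$ such sequences. By (F4), the probability that for some choice of sequences at least half of the $n|J|$ events $\mathcal B_{z_i}$ occur is at most
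\[
\big(Cr^2(2C)^n\eta^{n/2p}\big)^{|J|}\le e^{-n|J|}
\]
for large $r$. Otherwise, by \eqref{eq:XWI} and Lemma \ref{lem:mass}, the at most $|J|$ positive clusters containing the crossings have total mass at least $\frac12n\eta^{10}|J|\ge2r^{3/4}|J|$. Then
\[
\Sigma:=\sum_{K\text{ heavy and positive}}M_K\ \ge\ r^{3/4}|J| .
\]

\noindent\textbf{Step 2.} Let $\mathcal N$ be the number of heavy clusters of either sign, and put $\tau=\exp(-\delta r^{3/4}/4)$. Condition as in Lemma \ref{lem:swap}. Each cluster is positive with probability at most $\min(1/2,e^{-\delta M_K/2})$. Hence
\[
\E[e^{\delta\Sigma/4}\mid\cdot\,]\le(1+\tau)^{\mathcal N},\qquad
\E\big[e^{-\int_UX}\mid\cdot\,\big]\ge\prod_K\cosh M_K\ge e^{\mathcal N}.
\]
By \eqref{eq:XWI} the second bound gives $\E e^{\mathcal N}\le e^{Cr^2|J|}$. By Jensen's inequality the first then gives
\[
\E e^{\delta\Sigma/4}\le\E e^{\tau\mathcal N}\le e^{C\tau r^2|J|}\le2^{|J|}.
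\]
So $\PP(\Sigma\ge r^{3/4}|J|)\le(2\tau)^{|J|}$. Since $\delta r^{3/4}\ge r^{5/8}$, the theorem follows. \qed

\subsection{Comparison with an independent copy}

Order pairs $\Phi=(\phi^1,\phi^2)$ increasingly in $\phi^1$ and decreasingly in $\phi^2$. Then $\{X>0\}$ is increasing in $\Phi$. The measure $\PP_s$ is positively associated and stochastically decreasing in $s$.

Let $\tilde s<s$, and let $\Phi\sim\PP_s$ and $\tilde\Phi\sim\PP_{\tilde s}$ be independent. Form the clusters of $(\phi^1-\tilde\phi^1)/\sqrt2$ and of $(\tilde\phi^2-\phi^2)/\sqrt2$, using new independent bridges. A \emph{defect} is a positive cluster of one of these two fields. Lemma \ref{lem:swap} and Theorem \ref{thm:defect} apply to both fields, with $h'-h=s-\tilde s$. For $S\subset\T$ let $\mathcal G_S$ be generated by the unordered pairs and the clusters of both fields, and by the signs of the clusters which meet $S$. Note that $\Phi|_S$ is $\mathcal G_S$-measurable.

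\begin{lemma}\label{lem:dec}
Let $F$ be an increasing function of $\Phi|_U$ with values in $[0,1]$. On the event that no defect meets both $S$ and $U$ we have $\E[F(\Phi)\mid\mathcal G_S]\le\E[F(\tilde\Phi)\mid\mathcal G_S]$. Consequently
\begin{equation}\label{eq:dec}
\E\big[F(\Phi)\,\big|\,\Phi|_S\big]\le\E_{\tilde s}F+\PP\big(\text{a defect meets $S$ and $U$}\,\big|\,\Phi|_S\big).
\end{equation}
\end{lemma}

\begin{proof}
Given $\mathcal G_S$, we have $F(\Phi)=f(\sigma)$ and $F(\tilde\Phi)=f(-\sigma)$, where $\sigma$ is the vector of signs of the clusters meeting $U$ and $f$ is increasing. On the stated event these signs are independent and each is negative with probability at least $1/2$. So $-\sigma$ dominates $\sigma$. For \eqref{eq:dec} use that $\tilde\Phi$ is independent of $\Phi$.
\end{proof}

We apply this to increasing percolation events by taking for $F$ their probability given the vertex values.

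We record a consequence of Theorem \ref{thm:defect} and a union bound. Suppose $s-\tilde s$ is bounded below, $r$ is large and $R\ge r$. For points $x_1,\dots,x_k$ at mutual distances at least $10R$,
\begin{equation}\label{eq:rare}
\PP\big(\text{each $B(x_i,R)$ meets a defect of diameter}\ge5r\big)\le\big(CR^2e^{-\sqrt r}\big)^k .
\end{equation}
The same bound holds under $\PP_s$ for clusters of $\{X>b\}$ in place of defects. Indeed $X-b=((\phi^1-2\pi/\beta)-\phi^2)/\sqrt2$, and $\phi^1-2\pi/\beta$ has law $\mu_{-h_*-s}$, so Theorem \ref{thm:defect} applies again.

\section{The height gap}\label{sec:height}

Let $\mathcal R_1=[-2r,2r]\times[-r,r]$ and $\mathcal R_2=[-r,r]\times[-2r,2r]$. Crossings of these rectangles are taken in the long direction.

\begin{lemma}\label{lem:nocross}
Fix $r\ge1$ and a smooth function $f$. The probability that $\{W+f>0\}$ crosses $\mathcal R_1$ and $\{W+f<2\gamma\}$ crosses $\mathcal R_2$ tends to $0$ as $\eps\to0$, uniformly in $N\ge10r$.
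\end{lemma}

\begin{proof}
To simplify notation let $r=1$. Let $\Psi$ be as in (F2), with $\Omega=(-4,4)^2$ and $\partial_+$ the union of the right and bottom sides. Let $E$ be the event that $\{\Psi>-\gamma\}$ crosses $\mathcal R_1$ and $\{\Psi<\gamma\}$ crosses $\mathcal R_2$.

It suffices to show $\PP(E)\to0$, because on $[-3,3]^2$ the law of $W+f-\gamma$ is contiguous to that of $\Psi$. To see this, write $W$ as a massive Dirichlet field in $\Omega$ plus an independent function. After multiplication by a cutoff this function has tight $H^1$ norm, and it is removed by Cameron--Martin, as are $f-\gamma$ and the mean of $\Psi$. The massive Dirichlet field has a density with respect to the massless one which is bounded in $L^2$.

\medskip\noindent\textbf{Step 1.} Let $E'$ be the event that $\mathbb A_+$ contains a crossing of $\mathcal R_1$ and $\mathbb A_-$ contains a crossing of $\mathcal R_2$. Suppose $\PP(E')\not\to0$. By (F2), with positive probability there are compact connected sets in $\overline\Omega_+\cap\mathcal R_1$ and in $\overline\Omega_-\cap\mathcal R_2$ which cross the respective rectangles. Since $\Omega_\pm$ are Jordan domains, an arbitrarily small deformation moves these sets into $\Omega_+$ and $\Omega_-$. They are then disjoint, which is impossible for crossings of two transversal rectangles. So $\PP(E')\to0$.

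\medskip\noindent\textbf{Step 2.} We attach the crossings in $E$ to the boundary. Fix a small $\zeta>0$. The field $\Psi+\gamma$ has boundary values $2\gamma$ and $0$. By (F1), with probability at least $1-e^{-c/\zeta}$ the set $\mathbb A_+$ contains a path from the right side of $\Omega$ to the line $x_1=4-2\zeta$ inside the strip $|x_2|<1$.

Let $\chi_+\ge0$ be smooth, compactly supported in $(1.2,4)\times(-1.15,1.15)$, and equal to $1$ on $\mathcal R=[1.5,4-\zeta]\times[-1.1,1.1]$. By (F1), the set $\{\Psi+H>-\gamma\}$ contains a Poisson process of excursions with intensity proportional to $H^2$. Hence, with probability tending to $1$ as $H\to\infty$, uniformly in small $\eps$, the set $\{\Psi+H\chi_+>-\gamma\}$ contains a horizontal crossing of $\mathcal R$ and vertical crossings of the parts $x_1\le2$ and $x_1\ge4-2\zeta$ of $\mathcal R$. These paths join any crossing of $\mathcal R_1$ to $\partial_+$.

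Do the same for $\mathbb A_-$ with the mirror image $\chi_-$ of $\chi_+$ in the diagonal. The supports of $\chi_+$ and $\chi_-$ are disjoint and avoid $\mathcal R_2$ and $\mathcal R_1$ respectively. We obtain
\[
\PP(E)\le\PP\big(\Psi+H(\chi_+-\chi_-)\in E'\big)+\alpha,
\]
where $\alpha$ is as small as we like for suitable $\zeta,H$. The first term tends to $0$ by Step 1 and Cameron--Martin.
\end{proof}

From now on $4\pi\le\beta^2<6\pi$. The lower bound is used only in the next proof.

\begin{proposition}\label{prop:rsw}
Let $s>0$.
\begin{enumerate}
\item[(a)] There is $c_1>0$ such that for every $r\ge1$ and fine cutoffs, each of the following has $\PP_s$-probability at least $c_1$: a dual path crosses $A(0,r,2r)$; a dual circuit in $A(0,r,2r)$ surrounds the origin.
\item[(b)] There is an integer $D\ge2$ such that for every large $r$ and fine cutoffs, $A(0,r,Dr)$ contains a dual circuit around the origin with $\PP_s$-probability at least $1-1/300$.
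\end{enumerate}
\end{proposition}

\begin{proof}
(a) The measure $\mu_{h_*}$ is invariant under $\phi\mapsto2\pi/\beta-\phi$, and $\mu_0$ under $\phi\mapsto-\phi$. So under $\PP_0$ the fields $X$ and $b-X$ have the same law. Put $\eta=\sqrt2c_0s$. The events
\[
E_1=\{\{X>\eta\}\text{ crosses }\mathcal R_1\},\qquad E_2=\{\{X<b-\eta\}\text{ crosses }\mathcal R_2\}
\]
therefore have the same $\PP_0$-probability. In \eqref{eq:XWI}, the function $I$ is within $\eta$ on $B(0,2r)$ of one of finitely many smooth functions $f$, independent of the cutoffs. Since $b\le2\gamma$, the event $E_1\cap E_2$ implies the event of Lemma \ref{lem:nocross} for one of them. Hence $\PP_0(E_1)\le2/3$ for fine cutoffs.

By Theorem \ref{thm:coupling}(ii), $\PP_s(\{X>0\}\text{ crosses }\mathcal R_1)\le\PP_0(E_1)$. So a dual path crosses $\mathcal R_1$ in the short direction with probability at least $1/3$. Now (a) follows from (F3) and FKG.

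(b) Let $F_k$ be the event that $A(0,8^kr,2\cdot8^kr)$ contains no dual circuit around the origin. Apply \eqref{eq:dec} with $\tilde s=s/2$ and $S=B(0,3\cdot8^{k-1}r)$. Together with Theorem \ref{thm:defect} and part (a) for $s/2$, this gives
\[
\PP_s(F_0\cap\dots\cap F_k)\le(1-c_1)\,\PP_s(F_0\cap\dots\cap F_{k-1})+2e^{-\sqrt r}.
\]
Iterate a fixed number of times.
\end{proof}

\section{A sharp threshold}\label{sec:sharp}

\begin{proposition}\label{prop:sharp}
Let $s_0>0$ and $\alpha>0$. For every large $L$ and fine cutoffs,
\[
\PP_{s_0}\big(\{X>0\}\text{ crosses }A(0,L,2L)\big)\le\alpha .
\]
\end{proposition}

\begin{proof}
Let $\cA$ be the event that a dual path crosses $A(0,L,2L)$. We will show that, for some $c>0$ and all $s\in[s_0/2,s_0]$,
\begin{equation}\label{eq:diff}
\partial_s\PP_s(\cA)\ge L^{c}\,\PP_s(\cA^c)-C .
\end{equation}
Integrating gives $\PP_{s_0}(\cA^c)\le CL^{-c}$. The event $\cA$ implies a short dual crossing of one of four $4L\times L$ rectangles. By the square root trick and (F3), their long dual crossings also have probability tending to $1$. These crossings form a circuit, which proves the proposition.

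To prove \eqref{eq:diff} we work under $\PP_s$ and define defects with $\tilde s=s_0/4$. Let $c_1,D$ be given by Proposition \ref{prop:rsw} for $\tilde s$. We use two small scales,
\[
\ell=(\log L)^3,\qquad\ell_0=(\log L)^{1/10}.
\]

\noindent\textbf{Step 1. Exploration.} Let $\cC$ be the set of dual vertices which lie in $B(0,L)$ or are joined to it by a dual path. Define $\cC'$ in the same way from the complement of $B(0,2L)$. Reveal all edges whose duals have an endpoint in $\cC$, together with their bridges and the values of $\Phi$ at their endpoints. Let $\cF$ be the resulting $\sigma$-algebra. Then $\cA^c\in\cF$, and in Steps 1--3 we work on $\cA^c$. The conditional law given $\cF$ satisfies FKG. The sets $\cC'$ and
\[
Z_a=\{w\in\cC':\operatorname{dist}(w,\cC)\le2a\}
\]
are decreasing functions of the unrevealed edges.

Let $\cE(x,r,a)$ be the event that some circuit of the dual lattice in $A(x,r,Dr)$ surrounds $x$ and has all its edges at distance more than $a$ from $\cC$ dual-open. If $Dr\le L/2$, then
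\begin{equation}\label{eq:glue}
\text{$B(x,r)$ meets $\cC$ and $\cC'$, and $\cE(x,r,a)$ holds}\quad\Longrightarrow\quad Z_a\cap A(x,r,Dr)\ne\emptyset .
\end{equation}
Indeed the circuit meets both $\cC$ and $\cC'$. We follow it from a point of $\cC'$ until it first comes within $2a$ of $\cC$.

Let $\cD(x,R,a)$ be the event that a defect of diameter at least $a/2$ meets $B(x,R+1)$. The event $\cE(x,r,a)^c$ is increasing, depends on vertices at distance at least $a/2$ from the revealed ones, and implies that the annulus contains no dual circuit around $x$. We apply \eqref{eq:dec} separately for each possible set $S$ of revealed vertices and obtain
\begin{equation}\label{eq:condrsw}
\PP(\cE(x,r,a)^c\mid\cF)\le\tfrac1{300}+\PP(\cD(x,Dr,a)\mid\cF).
\end{equation}
By \eqref{eq:rare} and Markov's inequality, the event $\mathcal T=\{\PP(\cD(0,4L,\ell)\mid\cF)\le1/L\}$ has probability at least $1-L^{-10}$. On $\mathcal T$ the same argument, applied to a dual crossing of $A(0,L,2L)$, gives
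\begin{equation}\label{eq:start}
\PP(Z_\ell\neq\emptyset\mid\cF)\ge c_1-1/L .
\end{equation}

\noindent\textbf{Step 2. Branching.} Let $D_1=3(2D)^{36}$ and $\rho_j=D_1^j\ell$. Consider nested grids of squares of side $\rho_j$, and let $n_j$ be the number of $\rho_j$-squares which meet $Z_\ell$. We claim that on $\mathcal T$
\begin{equation}\label{eq:branch}
\E[n_{j+1}\mid\cF]\le\tfrac12\E[n_j\mid\cF]\qquad\text{if }\rho_{j+1}\le L/2 .
\end{equation}
Let $Q$ be a $\rho_j$-square with centre $x$. Call it \emph{lonely} if it meets $Z_\ell$ but $Z_\ell\cap B(x,\rho_{j+1}/2)$ meets fewer than $36$ of the $\rho_j$-squares.

If $Q$ meets $Z_\ell$, then $B(x,3\rho_j)$ meets both $\cC$ and $\cC'$. The annuli $A(x,u_k,Du_k)$ with $u_k=3\rho_j(2D)^k$, $0\le k\le35$, are more than $\rho_j$ apart. So by \eqref{eq:glue}, if $Q$ is lonely then one of the $36$ increasing events $\cE(x,u_k,\ell)^c$ occurs. Each has conditional probability at most $1/150$ by \eqref{eq:condrsw}. The event that $Q$ meets $Z_\ell$ is decreasing, so FKG gives
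\[
\PP(Q\text{ lonely}\mid\cF)\le\tfrac14\,\PP(Q\cap Z_\ell\ne\emptyset\mid\cF).
\]
A $\rho_{j+1}$-square which meets $Z_\ell$ either contains a lonely square, or contains together with its eight neighbours $36$ smaller squares meeting $Z_\ell$. Hence $n_{j+1}\le\#\{\text{lonely squares}\}+\frac9{36}n_j$, and \eqref{eq:branch} follows. With \eqref{eq:start} we conclude that on $\mathcal T$, for some $c_2>0$ and all $j$ with $\rho_j\le L/2$,
\begin{equation}\label{eq:many}
\bar n:=\E[n_0\mid\cF]\ge L^{c_2},\qquad\E[n_j\mid\cF]\le2^{-j}\bar n .
\end{equation}

\noindent\textbf{Step 3. Passing to the scale $\ell_0$.} Let $Q$ be an $\ell$-square with centre $x$. Call it \emph{exceptional} if $\PP(\cD(x,3D\ell,\ell_0)\mid\cF)>1/300$. Call it \emph{high} if a cluster of $\{X>b\}$ of diameter at least $\ell_0$ meets $B(x,4D\ell)$. Fix $j$ with $(\log L)^3\le2^j<2(\log L)^3$, so that $\rho_j\le(\log L)^C$. Let $\mathcal H$ be the event that each $\rho_j$-square meeting $B(0,3L)$ contains at most $(\log L)^2$ exceptional squares and at most $(\log L)^2$ high squares. We claim that $\PP(\mathcal H^c)\le L^{-10}$.

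Among any $(\log L)^2/600$ squares there are $k\ge c(\log L)^2$ whose centres are $50D\ell$ apart. By \eqref{eq:rare}, the probability that $\cD(x,3D\ell,\ell_0)$ occurs for at least $(\log L)^2/600$ squares in a given $\rho_j$-square is therefore at most
\[
\big((\log L)^Ce^{-c\sqrt{\ell_0}}\big)^k\le L^{-20}.
\]
If the $\rho_j$-square contains more than $(\log L)^2$ exceptional squares, this event has conditional probability at least $1/600$. So the latter happens with probability at most $600L^{-20}$. High squares are bounded directly by the version of \eqref{eq:rare} for $\{X>b\}$. A union bound proves the claim.

Call $Q$ \emph{useful} if it meets $Z_\ell$, is not high, and $\cE(x,3\ell,\ell_0)$ holds. If $Q$ is not exceptional, then by \eqref{eq:condrsw} and FKG
\[
\PP\big(Q\cap Z_\ell\neq\emptyset,\ \cE(x,3\ell,\ell_0)\mid\cF\big)\ge\tfrac12\PP(Q\cap Z_\ell\ne\emptyset\mid\cF).
\]
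On $\mathcal H$ at most $2(\log L)^2n_j$ of the squares meeting $Z_\ell$ are exceptional or high. By \eqref{eq:many}, on $\mathcal T$ the conditional expectation of the number of useful squares is thus at least $\frac14L^{c_2}-CL^2\PP(\mathcal H^c\mid\cF)$.

\medskip\noindent\textbf{Step 4. Pivotal boxes.} For $z\in\ell_0\Z^2\cap B(0,3L)$ let $\cA_z\supset\cA$ be the event that $\cA$ holds for the field $X-b\one_{B(z,6\ell_0)}$. Suppose that $\cA^c$ holds and $Q$ is useful. By \eqref{eq:glue} there is $z$ within $3D\ell+\ell_0$ of $x$ such that $B(z,3\ell_0)$ meets both $\cC$ and $\cC'$. As $Q$ is not high, $\{X>b\}$ does not cross $A(z,3\ell_0,5\ell_0)$. The lowered field therefore has a dual circuit in this annulus, which joins $\cC$ to $\cC'$. So $\cA_z$ holds. Each $z$ arises from a bounded number of squares, and Step 3 gives
\begin{equation}\label{eq:piv}
\sum_z\big(\PP_s(\cA_z)-\PP_s(\cA)\big)\ge cL^{c_2}\PP_s(\cA^c)-1 .
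\end{equation}

\noindent\textbf{Step 5. The derivative.} Let
\[
Y_z=-C_1b\int_{B(z,6\ell_0+2)}(X-\E_sX).
\]
Apply Theorem \ref{thm:coupling}(iii) to both components with $R=b/\sqrt2$. It shows that $\PP_s(\cA_z)$ is at most the probability of $\cA$ under $\PP_s$ tilted by $e^{Y_z}$. Since $\E_se^{Y_z}\ge1$, and both $\one_\cA$ and $Y_z$ are decreasing,
\[
\PP_s(\cA_z)-\PP_s(\cA)\le\Cov_s(\one_\cA,e^{Y_z}).
\]
Put $T=(\log L)^{3/4}$. The function $y\mapsto e^Ty-e^{y\wedge T}$ is increasing, so by FKG
\[
\Cov_s(\one_\cA,e^{Y_z})\le e^T\Cov_s(\one_\cA,Y_z)+\E_s[e^{Y_z};Y_z>T].
\]
By \eqref{eq:XWI}, $\E_se^{uY_z}\le\exp(Cu^2\ell_0^2)$ for $u\ge1$. Taking $u=1+(\log L)^{1/2}$ shows that the last term is at most $L^{-10}$.

Finally $\partial_s\PP_s(\cA)=\sqrt2\Cov_s(\one_\cA,-\int X)$, and $\Cov_s(\one_\cA,-X_w)\ge0$ for each vertex $w$. The boxes $B(z,6\ell_0+2)$ have bounded overlap. Hence the left side of \eqref{eq:piv} is at most $Ce^T\partial_s\PP_s(\cA)+1$. Since $e^T=L^{o(1)}$, this proves \eqref{eq:diff}.
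\end{proof}

\section{Exponential clustering}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:perc}}

Let $E_x$ be the event that $\{X>0\}$ crosses $A(x,L,2L)$, and put $q_s(I)=\PP_s(\bigcap_{x\in I}E_x)$. Fix a large absolute constant $\kappa$. We show that, for $L$ large and fine cutoffs,
\begin{equation}\label{eq:product}
q_s(I)\le e^{-\kappa|I|}
\end{equation}
for every $I\subset B(0,N/4)$ contained in a coset of $21L\Z^2$. To obtain a true exponential rate we split $I$ into interleaved halves, so that the separation grows at each step.

For $j\ge0$ put
\[
\mathbb L_j=21L\big(2^{\lceil j/2\rceil}\Z\times2^{\lfloor j/2\rfloor}\Z\big),\quad R_j=3L\,2^{\lfloor j/2\rfloor},\quad s_j=s-\sum_{i<j}R_i^{-1/80},\quad\tau_j=R_j^{-1/4}.
\]
Points of $\mathbb L_j$ are at least $7R_j$ apart. For large $L$ we have $s_j\ge s/2$. By Proposition \ref{prop:sharp} we may also assume $\PP_{s/2}(E_x)\le e^{-2\kappa}$.

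We prove by downward induction that $q_{s_j}(I)\le e^{-\kappa_j|I|}$ for all $I\subset B(0,N/4)$ contained in a coset of $\mathbb L_j$, with suitable $\kappa_j\le2\kappa$. This holds with $\kappa_j=2\kappa$ if $|I|\le1$, and hence for all $I$ once $j$ is large.

For the induction step let $|I|\ge2$, so that $N\ge10R_j$. Split $I=I_0\cup I_1$ according to the two cosets of $\mathbb L_{j+1}$. Take $\Phi\sim\PP_{s_j}$ and $\tilde\Phi\sim\PP_{s_{j+1}}$, and let $S$ be the complement of $\bigcup_{x\in I_1}B(x,2R_j)$. Let $\mathcal J$ be the set of $x\in I_1$ such that a defect meets both $S$ and $B(x,R_j)$. This set is $\mathcal G_S$-measurable, and the events $E_x$, $x\in I_0$, depend only on $S$. On $\{\mathcal J=J\}$ we drop the events $E_x$, $x\in J$, and apply Lemma \ref{lem:dec} to those with $x\in I_1\setminus J$. Together with Theorem \ref{thm:defect} this gives
\[
q_{s_j}(I)\le\sum_{J\subset I_1}\min\Big\{q_{s_j}(I_0)\,q_{s_{j+1}}(I_1\setminus J),\ \big(2e^{-\sqrt{R_j}}\big)^{|J|}\Big\}.
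\]
We use $q_{s_j}\le q_{s_{j+1}}$, the induction hypothesis and $\min(u,v)\le u^{1-\tau_j}v^{\tau_j}$. The result is
\[
q_{s_j}(I)\le e^{-(1-\tau_j)\kappa_{j+1}|I|}\big(1+2e^{2\kappa}e^{-R_j^{1/4}}\big)^{|I|}.
\]
So we can take $\kappa_j=(1-\tau_j)\kappa_{j+1}-2e^{2\kappa}e^{-R_j^{1/4}}$. For large $L$ the total loss is at most $\kappa$, whatever the number of steps. This proves \eqref{eq:product}.

Now let $20L\le R\le N/4$. A crossing of $A(0,1,R)$ yields a $*$-connected subset of $L\Z^2\cap B(0,R/2)$ which contains the origin and has $n=\lfloor R/4L\rfloor$ points, such that $E_x$ holds at each of them. There are at most $C^n$ such sets, with $C$ absolute. Each has at least $n/441$ points in one coset of $21L\Z^2$. By \eqref{eq:product} the crossing has probability at most $C^ne^{-\kappa n/441}$. For $\kappa$ large this is at most $e^{-n}$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

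Let $h=m^2\theta/\beta\in(0,h_*)$ and $0<s\le\min(h,h_*-h)$. For $(\phi^1,\phi^2)\sim\mu_h\otimes\mu_h$ we have
\[
\Cov(F,G)=\tfrac12\E\big[(F(\phi^1)-F(\phi^2))(G(\phi^1)-G(\phi^2))\big].
\]
By Lemma \ref{lem:swap} the signs of the clusters are conditionally independent and symmetric. If no cluster meets both $U$ and $V$, then flipping all clusters which meet $U$ changes the sign of the first factor and preserves the second. Hence
\[
|\Cov(F,G)|\le4\|F\|_\infty\|G\|_\infty\,\PP\big(\{X>0\}\text{ joins $U$ to $V$}\big).
\]
The measure $\mu_h\otimes\mu_h$ is stochastically dominated by $\PP_s$. So \eqref{eq:main} follows from Theorem \ref{thm:perc} with $R=\operatorname{dist}(U,V)/2$ and a union bound over unit squares. The constants depend on $\theta$ only through $s$. \qed

\subsection{Proof of Theorem \ref{thm:gap}}

By Theorem \ref{thm:coupling}(i), $\varphi$ is a free field plus a uniformly bounded function. This gives tightness and Gaussian tails. The lattice measures are invariant under lattice translations and reflection positive with respect to the coordinate axes. Hence any limit point $\nu$ is translation invariant and reflection positive. The bound \eqref{eq:main} passes to $\nu$ for bounded continuous functions of finitely many $\varphi(f_i)$, $f_i\in C_c^\infty$.

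Such functions $F$, with test functions supported at positive times, span a dense subspace of the Osterwalder--Schrader Hilbert space. Let $H$ be the Hamiltonian, $\hat F$ the vector defined by $F$, and $\hat 1$ the vacuum. Then \eqref{eq:main} gives
\[
0\le\langle\hat F,e^{-tH}\hat F\rangle-|\langle\hat1,\hat F\rangle|^2\le C_Fe^{-ct}.
\]
So the component of $\hat F$ orthogonal to the vacuum has spectral measure supported in $[c,\infty)$. By density the same holds for every vector. \qed

\appendix

\section{Estimates on the renormalised potential}\label{app:uv}

We prove Lemma \ref{lem:uv}. Put $z=|\lambda|M^{-2+\beta^2/4\pi}$ and choose $t_1$ so that $z$ is small and $M\ge1$ for $t\ge t_1$.

Suppose first that $\eps M\le1$. We use the Brydges--Kennedy expansion in the form proved in \cite[Section 3]{BB}; see also \cite[Section 2]{BH}. For $\beta^2<6\pi$ and small $z$, uniformly in $\eps$ and $N$,
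\[
V_t(u)=\mathrm{const}+\sum_{n\ge1}\frac1{n!}\sum_{\sigma\in\{\pm1\}^n}\int v_n(x,\sigma)\,e^{i\beta\sum_k\sigma_ku(x_k)}\,\dd x_1\cdots\dd x_n ,
\]
where the kernels are symmetric and satisfy
\[
\sup_{x_1}\sum_\sigma\int|v_n|\,\dd x_2\cdots\dd x_n\le M^2n^{n-2}(Cz)^n\quad(n\neq2),\qquad
|v_2|\le Cz^2M^4\big|1-e^{-\sigma_1\sigma_2\beta^2G_t(x_1,x_2)}\big| .
\]
In $G_t\nabla V_t(u)(w)$ the $n$-th term acquires the factor $i\beta\sum_k\sigma_kG_t(w,x_k)$. In $(G_t\operatorname{Hess}V_t(u)g)(w)$ it acquires a further factor of modulus at most $\beta n\|g\|_\infty$. It is enough to bound the two series by $Cz$ and $Cz\|g\|_\infty$.

Since $\int G_t(w,\cdot)=M^{-2}$, the terms with $n\neq2$ obey these bounds. So does the term $n=2$ with equal charges, because $1-e^{-\beta^2G_t}\le\beta^2G_t$. For opposite charges we use
\[
\int|G_t(w,x)-G_t(w,x+v)|\,\dd x\le\frac{C|v|}{M},\qquad\int\big(e^{\beta^2G_t(0,v)}-1\big)|v|\,\dd v\le CM^{-3}.
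\]
The second bound holds since $e^{\beta^2G_t(0,v)}\le C(M|v|)^{-\beta^2/2\pi}$ for $M|v|\le1$, the kernel decays exponentially beyond, and $\beta^2/2\pi<3$. This term is therefore at most $Cz^2$, respectively $Cz^2\|g\|_\infty$.

Now suppose $\eps M>1$. Then $\lambda'=\lambda\eps^{-\beta^2/4\pi}$ satisfies $|\lambda'|\le zM^2$. Integration by parts under $\mu_{t,y}$ gives $e_t(y)=-\lambda'\beta\,G_t\E[\sin\beta\phi]$, which is bounded by $\beta z$. It also shows that the derivative of $e_t(y)(w)$ in the direction $G_t^{-1}g$ is
\[
\Cov(\phi_w,\langle G_t^{-1}g,\phi\rangle)-g(w)=-\lambda'\beta\Cov(\phi_w,\langle g,\sin\beta\phi\rangle).
\]
By FKG the right side is at most $\beta^2zM^2\chi_w\|g\|_\infty$ in modulus, where $\chi_w=\Cov(\phi_w,\int\phi)$. Taking $g=1$ gives $M^2\chi_w\le2$ for small $z$. The derivative is thus bounded by $2\beta^2z\|g\|_\infty$. \qed

\section{The mass of a crossing cluster}\label{app:mass}

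We prove Lemma \ref{lem:mass}. Let $z=0$, $O=O_0$ and $\rho=\eta^8$. If $\eps>\rho/10$ we take $\mathcal B_0=\emptyset$, since the vertices of the path alone contribute at least $\eps\eta\ge\eta^{10}$. So assume $\eps\le\rho/10$. A \emph{local cluster} is a cluster of a configuration restricted to $O$. It is \emph{crossing} if it crosses $A(0,1,r_1)$.

\medskip\noindent\textbf{Step 1. Choice of $r_1$.} Let $y\in\Z^2$ with $|y|=r_1\ge10$. Give the value $1$ to the boundary vertices attached to $B(0,1)$ and to $B(y,1)$, and $0$ to the others. This is the free field with source $f_0+f_y$, where $f_x=m^2\one_{B(x,1)}$. Flipping the clusters attached to the second group of boundary vertices shows that the two groups are connected with probability
\[
1-\exp(-2\langle f_0,G_0f_y\rangle)\le Ce^{-cr_1}.
\]
In the representation (F1), with probability at least $c$ and independently of the loops, an excursion from the first group contains a circuit in $A(0,1,2)$ and one from the second group contains a circuit in $A(y,1,2)$. Hence the loop soup alone joins $B(0,1)$ to $B(y,1)$ with probability at most $Ce^{-cr_1}$. Summing over $y$, we can fix $r_1$ so that the loop soup crosses $A(0,1,r_1)$ with probability at most $1/2$.

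\medskip\noindent\textbf{Step 2. Counting clusters.} Let $\mathcal N_a$ be the number of crossing local clusters of $\{W>a\}$. We claim that $\E\mathcal N_0^2\le C$. By (F1), such a cluster contains one of the following:
\begin{itemize}
\item a piece of a loop which crosses $A(0,r_1,r_1+2)$, or
\item a crossing cluster of the soup of those loops which stay in the interior of $O$.
\end{itemize}
Distinct local clusters contain distinct such objects. The loops which cross $A(0,r_1,r_1+2)$ at least $k$ times have measure at most $Ce^{-ck}$, because the walk is killed with positive probability during each crossing. So the number of objects of the first kind has a bounded second moment. Explore the clusters of the restricted soup one at a time. The remaining loops always form a soup in a smaller domain, so by Step 1 there are $k$ or more objects of the second kind with probability at most $2^{-k}$. This proves the claim. By Cameron--Martin and Cauchy--Schwarz it follows that $\E\mathcal N_{\eta/2}\le C$.

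\medskip\noindent\textbf{Step 3. A fixed level.} Let $\mathcal B$ be the event that some crossing local cluster of $\{W>\eta/2\}$ is contained in a local cluster $K'$ of $\{W>0\}$ with $\int_{K'}W<\eta^{10}$. We show that
\begin{equation}\label{eq:light}
\PP(\mathcal B)\le C\exp(-c\eta^{-6}).
\end{equation}
Fix a vertex. Reveal the closure $K$ of its component in the set where $W>\eta/2$ on the metric graph of $O$, and suppose that $K$ is crossing. By the strong Markov property \cite{Lup}, the field off $K$ is a free field with boundary values at least $\eta/2$ on $K$. Let $\hat W$ be the massive free field in $O\setminus K$ with value $\eta/2$ on $K$ and $0$ on the rest of the boundary. By (F1), the mass of $K'$ dominates that of the positive cluster of $\hat W$ attached to $K$.

Let $\mathsf U$ be the set of vertices in $B(0,r_1)$ within distance $\rho$ of a vertex of $K$. Its area satisfies $|\mathsf U|\ge c\rho$. The set $K$ contains a lattice path of diameter at least $1$ through each of its vertices. By planarity, the walk started at $x\in\mathsf U$ hits $K$ within time $\rho^2$, before it is killed or leaves $B(x,2\rho)$, with probability at least $c$. Therefore $\E\hat W\ge c\eta$ on $\mathsf U$, and the walk spends an expected time at most $C\rho^2$ in $\mathsf U$ before hitting $K$. So the Gaussian variable $\int_{\mathsf U}\hat W$ has mean at least $c\eta|\mathsf U|$ and variance at most $C\rho^2|\mathsf U|$.

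Let $\mathcal M$ be the integral of $\hat W$ over the part of $\mathsf U$ attached to $K$, including $K$ itself. The other clusters have symmetric signs, so $\mathcal M=\E[\int_{\mathsf U}\hat W\mid|\hat W|]$. By Jensen's inequality $\mathcal M$ satisfies the same exponential moment bounds as $\int_{\mathsf U}\hat W$. Hence
\[
\PP\big(\mathcal M\le\tfrac c2\eta|\mathsf U|\big)\le\exp(-c'\eta^2|\mathsf U|/\rho^2)\le\exp(-c''\eta^{-6}),
\]
and $\frac c2\eta|\mathsf U|\ge\eta^{10}$ for small $\eta$. Order the vertices, and sum this bound over vertices, on the event that the vertex is the first one of a crossing $K$. We obtain $\PP(\mathcal B)\le\E[\mathcal N_{\eta/2}]\exp(-c\eta^{-6})$, which is \eqref{eq:light}.

\medskip\noindent\textbf{Step 4. All drifts at once.} Discretise on a grid of mesh $c\eta^2$. This gives a family of at most $\exp(\eta^{-5})$ functions $f$, supported in $B(0,r_1+3)$ and with $\langle f,G_0^{-1}f\rangle\le\eta^{-5}$, such that every $I$ with $\|I\|_{C^{1/2}}\le C_0$ satisfies $I-\eta/2\le f\le I$ on $O$ for some $f$ in the family. Let $\mathcal B_0$ be the event that $W+f\in\mathcal B$ for some such $f$. By \eqref{eq:CM} and \eqref{eq:light},
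\[
\PP(\mathcal B_0)\le C\exp(2\eta^{-5}-c\eta^{-6})\le\eta .
\]
Within $O$, a path of $\{W+I>\eta\}$ is a path of $\{W+f>\eta/2\}$. Outside $\mathcal B_0$, if it crosses $A(0,1,r_1)$, it lies in a local cluster of $\{W+f>0\}$ of mass at least $\eta^{10}$. Since $f\le I$ on $O$, the lemma follows. \qed

\end{document}
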